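\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{bekezd}[equation]{}

\newcommand{\cV}{\mathcal{V}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\et}{\mathcal{T}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\frA}{\mathfrak{A}}
\newcommand{\frc}{\mathfrak{c}}
\newcommand{\frsw}{\mathfrak{sw}}
\newcommand{\HFh}{\widehat{HF}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\tp}{top}

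\begin{document}

\title{Lattice cohomology and the Seiberg--Witten invariants of arbitrary rational homology 3--spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every closed connected oriented 3--manifold is an integral surgery on an $L$--space link, which answers a question of Y.~Liu. The link can be chosen so that its $H$--function is determined by its linking numbers. For such a presentation of an arbitrary rational homology sphere, the normalized Euler characteristic of N\'emethi's lattice cohomology of the linking matrix gives the Seiberg--Witten invariant. The lattice cohomology also converges to the Heegaard Floer homology and determines it up to an explicitly bounded power of $U$. The two are isomorphic if the presentation has at most two bad edges, and for asymptotically all $spin^c$--structures of highly twisted presentations.
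\end{abstract}

\section{Introduction}

Let $M$ be an oriented rational homology 3--sphere, with Seiberg--Witten invariants $\frsw_\sigma(M)$, $\sigma\in\mathrm{Spin}^c(M)$. If $M$ is plumbed along a negative definite tree, these numbers can be read from the intersection matrix. N\'emethi associated with that matrix a weighted cubical complex and its lattice cohomology \cite{N1}, and proved in \cite{N2} that the normalized Euler characteristic equals $-\frsw_\sigma(M)$. Ozsv\'ath, Stipsicz and Szab\'o constructed a spectral sequence from the lattice theory of a plumbing tree to Heegaard Floer homology \cite{OSS}, and Zemke showed that the two theories are isomorphic \cite{Z1}. All of this concerns graph manifolds. The linking matrix of a general surgery diagram carries no comparable information: the $(+1)$--surgeries on all knots have the same matrix.

The aim of this paper is to show that the obstacle lies in the choice of the diagram and not in the manifold. Every 3--manifold has a diagram for which N\'emethi's construction, applied to the linking matrix, is valid.

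To state the results, let $\cK=\bigcup_{v\in\cV}K_v\subset S^3$ be an oriented link with $n$ components, and write $\cK_I$ for the sublink indexed by $I\subset\cV$. Recall that $\cK$ is an \emph{$L$--space link} if all its sufficiently large positive surgeries are $L$--spaces \cite{GN,Liu}. Let $H_I$ be the $H$--function of $\cK_I$, see (\ref{ss:surg}). We say that $\cK$ is \emph{of lattice type} if it is an $L$--space link and
\begin{equation}\label{eq:H}\tag{1.1}
H_I(s)=\max_{J\subset I}\Big(\tfrac12\lk(\cK_J,\cK_{I\setminus J})-\sum_{v\in J}s_v\Big)\qquad\mbox{for all $I$ and $s$.}
\end{equation}

\medskip
\noindent{\bf Theorem A.} {\it Every closed connected oriented 3--manifold is obtained by integral surgery on an $L$--space link in $S^3$. The link can be chosen of lattice type and with unknotted components.}
\medskip

The links are explicit. They come from plane graphs with integer weights on the edges, whose negative edges lie in a spanning tree. We call these \emph{admissible networks}, and the edges of the tree with weight $\leq0$ are called \emph{bad}; see (\ref{ss:net}). Plumbing trees are a special case.

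Suppose now that $\cK$ is framed, with non--degenerate linking matrix $\Lambda$, and that $M$ is the result of the surgery. Let $b^+$ be the number of positive eigenvalues of $\Lambda$. Each $\sigma\in\mathrm{Spin}^c(M)$ is a class of characteristic elements $k$, and these are the vertices of a cubical decomposition of $\R^n$. Set
\begin{equation}\label{eq:w}\tag{1.2}
w(k)=-\frac{k^2-2n-3\sign\Lambda}{8}=-\frac{k^2-\sign\Lambda}{8}+\frac{b^+}{2},
\end{equation}
and give each cube the largest weight of its vertices. The lattice cohomology $\bH^*(\Lambda,\sigma)$ is the sum of the compactly supported cohomology groups of the sublevel sets, with coefficients in $\F=\Z/2$; see (\ref{ss:lat}). For negative definite $\Lambda$ this is the definition used in \cite{N2}. After ties between equal weights are broken, let $i(k)$ be the sum of $(-1)^{\dim\square}$ over the cubes $\square$ whose highest vertex is $k$.

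\medskip
\noindent{\bf Theorem B.} {\it Let the rational homology sphere $M$ be a surgery on a link of lattice type, with linking matrix $\Lambda$. Then $\bH^*(\Lambda,\sigma)$ is the sum of a single tower, contained in $\bH^{b^+}$, and a finite module. Moreover,
$$\frsw_\sigma(M)=-eu(\bH^*(\Lambda,\sigma))=-(-1)^{b^+}\sum_{k\in\sigma}i(k)\cdot\frac{k^2-\sign\Lambda}{8},$$
and the sum has finitely many non--zero terms.}
\medskip

By Theorem A this applies to every rational homology sphere, hyperbolic or not. For an integral homology sphere it is a formula for the Casson invariant in terms of a linking matrix. The next result compares the modules themselves.

\medskip
\noindent{\bf Theorem C.} {\it Keep the assumptions of Theorem B. If the link comes from an admissible network, let $b$ be the number of bad edges; otherwise let $b=n$. Put $m=\lfloor b/2\rfloor$.

(a) There is a spectral sequence of graded $\F[U]$--modules from $\bH^*(\Lambda,\sigma)$ to $HF^+(-M,\sigma)$. Its differentials raise the cohomological degree by odd numbers $\geq3$.

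(b) There are $\F[U]$--linear maps of degree $-2m$ in both directions between $\bH^*(\Lambda,\sigma)$ and $HF^+(-M,\sigma)$, whose two compositions equal $U^{2m}$. In particular, the $d$--invariants of the two modules differ by at most $2m$, and so do the $U$--torsion orders of their reduced parts.

(c) If $b\leq2$, then $HF^+(-M,\sigma)\cong\bH^*(\Lambda,\sigma)$ as graded $\F[U]$--modules.

(d) Fix an admissible network with $\det\Lambda\neq0$ and any number of bad edges, and multiply its weights by $t\in\Z_{>0}$. The proportion of the $spin^c$--structures for which the isomorphism of (c) holds tends to $1$ as $t\to\infty$.}
\medskip

We do not prove that the spectral sequence always degenerates. Nor do we claim that $\bH^*(\Lambda,\sigma)$, beyond its Euler characteristic, is independent of the presentation. Degeneration is related to the formality of link Floer complexes, which is known for plumbed and for two--component $L$--space links; see \cite{CZZ}, and \cite{HSZ} for links with more components.

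Liu asked whether every 3--manifold is a surgery on an $L$--space link, or at least on a generalized one, where the large surgeries may have mixed signs \cite[Question 1.19]{Liu}. He noted that a positive answer would offer a way to compute Heegaard Floer homology. Agol \cite{A} settled the generalized version, using the chainmail presentations of Matveev and Polyak \cite{MP}. We start from the same presentations, and remove the mixed signs by handle slides along a spanning tree.

The $L$--space statement in Proposition \ref{prop:sharp} is Agol's. The computation of the correction terms there adapts the argument of Ozsv\'ath and Szab\'o for alternating links \cite{OS2}. The passage from the link surgery formula \cite{MO} to a cubical complex follows \cite{OSS,Liu}, and (\ref{ss:red}) is modelled on the reduction theorem of L\'aszl\'o and N\'emethi \cite{LN}. The bound in Theorem C(b) comes from Lemma \ref{lem:gauge}, which removes the higher differentials by a change of basis with bounded denominators.

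\section{Notations and preliminary results}

\subsection{Networks and their links}\label{ss:net}

A \emph{network} is a finite graph $\Gamma$ embedded in the plane $\R^2\subset S^3$, with an integer weight $c_e$ on each edge. Loops and multiple edges are allowed. Each vertex is either \emph{free} or \emph{grounded}, and $\cV$ is the set of the free ones. We draw the vertices as small disjoint discs and the edges as disjoint arcs.

Let $C_e$ be the boundary of the vertical rectangle $e\times[-1,1]$. Surgery with coefficients $-1/c_e$ on the circles $C_e$ gives $S^3$ again. It inserts $c_e$ right--handed full twists into the strands passing through the rectangle of $e$; we call this \emph{twisting}.

For a subtree $\tau\subset\Gamma$ with only free vertices, let $K_\tau$ be the boundary of a regular neighbourhood of $\tau$ in the plane. It is oriented counterclockwise and framed by the plane. Twisting the circles $K_{\{v\}}$, $v\in\cV$, gives a framed link $\cK(\Gamma)$. Let $X(\Gamma)$ be the trace of the surgery on it, and $M(\Gamma)=\partial X(\Gamma)$.

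A class $l\in H_2(X(\Gamma))$ is an integer valued function on $\cV$, which we extend by zero to the grounded vertices. Orient the edges, and let $x_e(l)$ be the difference of the values of $l$ at the two ends of $e$. The intersection form is
\begin{equation}\label{eq:form}
l^2=\sum_e c_e\,x_e(l)^2 .
\end{equation}

An edge of weight $\pm1$ between distinct free vertices produces a clasp with linking number $\mp1$. An edge from a free vertex to a grounded one only changes a framing. Hence the links $\cK(\Gamma)$ are Polyak's chainmail links, with arbitrary integral framings.

\begin{theorem}[{\cite[Theorem 7.1]{MP}, see \cite[Theorem 2.2]{A}}]\label{th:P}
Every closed connected oriented 3--manifold is of the form $M(\Gamma)$.
\end{theorem}

Let $\widehat\Gamma$ be the abstract graph obtained by identifying all the grounded vertices to one root, and let $T$ be a spanning tree of $\widehat\Gamma$. For $v\in\cV$, let $e_v\in T$ be the first edge on the path from $v$ to the root. Let $\tau_v$ be the subtree formed by $v$ and its descendants. Choose the neighbourhoods of the trees $\tau_v$ to be disjoint or nested, as the trees themselves are. Twisting the curves $K_{\tau_v}$ gives a framed link $\cK(\Gamma,T)$ with components indexed by $\cV$.

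\begin{lemma}\label{lem:top}
(a) The trace of $\cK(\Gamma,T)$ is $X(\Gamma)$. The classes $E_v$ of its components form the basis dual to the forms $x_{e_v}$, suitably oriented.

(b) Adding $1$ to $c_{e_v}$ adds $1$ to the framing of the $v$--th component and changes nothing else. Deleting this component gives $\cK(\Gamma/e_v,T/e_v)$. Here the merged vertex is grounded if one end of $e_v$ is.

(c) Erasing a loop of $\widehat\Gamma$ does not change $\cK(\Gamma)$.
\end{lemma}

\begin{proof}
(a) Treat the vertices in an order going from the leaves to the root. When the children $u$ of $v$ have been treated, slide $K_{\{v\}}$ over each $K_{\tau_u}$, using a planar band along $e_u$. The result is $K_{\tau_v}$ with the planar framing. These slides take place in the complement of the circles $C_e$, so they remain handle slides after twisting. The class $E_v$ is the characteristic function of $\tau_v$.

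(b) The rectangle of $e_v$ meets the link in a single point, which lies on $K_{\tau_v}$. This gives the first statement. All the other curves are disjoint from $e_v$ and from the discs at its ends. So, once $K_{\tau_v}$ is deleted, we may merge $e_v$ and these two discs into one vertex.

(c) If both ends of $e$ are grounded, its rectangle misses the link. Suppose that $e$ is a loop at $v\in\cV$, and join its endpoints by an arc $\alpha$ inside the disc of $v$. Stretch $C_e$ to $\partial(e\times[-2,2])$. Its top and bottom sides can now be moved over and under all the other circles until they project to $\alpha$. Then $C_e$ bounds $\alpha\times[-2,2]$, which is disjoint from all the other curves.
\end{proof}

\begin{definition}
The pair $(\Gamma,T)$ is an \emph{admissible network} if $c_e\geq0$ for all $e\notin T$. Its \emph{bad edges} are the edges $e\in T$ with $c_e\leq0$.
\end{definition}

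For a plumbing tree, give weight $1$ to the edges, adjust each framing by one grounded edge, and let $T$ consist of the grounded edges. This recovers the usual plumbing link, up to the orientation of its components.

Another example is the Tait graph of a link diagram, with weights $\pm1$ and one vertex grounded. In this case (\ref{eq:form}) is the Goeritz form and $M(\Gamma)$ is the branched double cover, up to orientation \cite{OS2,G}. Thus Theorem C(c) applies when the determinant is non--zero and the diagram becomes alternating after two crossing changes which are not on parallel edges.

\subsection{$L$--space links and the surgery formula}\label{ss:surg}

We normalize $HF^-(S^3)$ to have top degree $0$. Then $HF^+(-M,\sigma)$ is the graded dual of $HF^-(M,\sigma)$, with the degrees negated.

Let $\cK$ be a framed link with $\det\Lambda\neq0$. Let $L$ be the second homology of its trace, with basis $\{E_v\}$ and intersection form $(\,,\,)$, and put $E_I=\sum_{v\in I}E_v$. The characteristic elements $k$ of the dual lattice lie in $L\otimes\Q$, and their classes modulo $2L$ are the $spin^c$--structures of $M$. The cube $(k,I)$ has vertices $k+2E_J$, $J\subset I$.

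For $I\subset\cV$ and $s_v\in\Z+\frac12\lk(K_v,\cK_{I\setminus v})$, $v\in I$, let $\frA^-(\cK_I,s)$ be the generalized Floer complex of \cite{MO}. If $\cK$ is an $L$--space link, then so is each sublink, and the homology of $\frA^-(\cK_I,s)$ is free of rank one over $\F[U]$ \cite{Liu}. Its top degree is $-2H_I(s)$; this defines $H_I$. We attach to the cube $(k,I)$ the vector $s=s(k,I)$ given by
\begin{equation}\label{eq:s}
2s_v=(k+E_I,E_v),\qquad v\in I.
\end{equation}
Since $w(k+2E_J)-w(k)=-\frac12\big((k,E_J)+E_J^2\big)$, substitution of (\ref{eq:s}) gives
\begin{equation}\label{eq:diff}
w(k+2E_J)-w(k)=\tfrac12\lk(\cK_J,\cK_{I\setminus J})-\sum_{v\in J}s_v .
\end{equation}

The next theorem collects what we use from Manolescu and Ozsv\'ath \cite{MO}, with the summands indexed by cubes. For the absolute gradings see \cite{Z2} in (a) and \cite{BG} in (b).

\begin{theorem}\label{th:MO}
Let $\cK$ be a framed $L$--space link with $\det\Lambda\neq0$.

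(a) The completed group $HF^-(M,\sigma)$ is the homology of a graded complex $\prod_\square\frA(\square)$, where $\square$ runs over the cubes with vertices in $\sigma$. Each $\frA(k,I)$ is a degree shifted model of $\frA^-(\cK_I,s(k,I))$, and its homology has top degree
$$|I|-2w(k)-2H_I(s(k,I)).$$
The differential maps $\frA(\square)$ to the factors of $\square$ and of its faces. Its component to a face of codimension one is an isomorphism on homology after inverting $U$.

(b) Fix $s$, let all the framings be sufficiently large, and choose $k$ with $s(k,\cV)=s$. Then
$$d(M,[k])=\frac{k^2-n}{4}-2H_\cV(s).$$
\end{theorem}

A \emph{tower} $\et^+_d$ is the module $\F[U,U^{-1}]/U\F[U]$, graded so that its lowest element has degree $d$. If $P=\et_d^+\oplus P_{red}$ is a graded module with $P_{red}$ finite, set
$$d(P)=d,\qquad eu(P)=-d/2+\sum_j(-1)^{j-d}\dim(P_{red})_j .$$
With the sign conventions of \cite{N2}, the theorems of Rustamov \cite{R} and Nicolaescu \cite{Ni} give, for every rational homology sphere,
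\begin{equation}\label{eq:RN}
\frsw_\sigma(M)=-eu(HF^+(-M,\sigma)).
\end{equation}

\subsection{The lattice cohomology}\label{ss:lat}

Consider the standard cubical decomposition of $\R^r$, and a weight function $w$ on its vertices with values in a coset of $\Z$ in $\Q$. Let $w(\square)$ be the maximum of $w$ on the vertices of $\square$. Let $S_N$ be the union of the cubes of weight $\leq N$, where $N$ runs over the same coset.

Let $C$ be the $\F$--vector space spanned by the cubes, with the coboundary $\delta$. The module $C^\infty=C\otimes\F[U,U^{-1}]$ has a basis $\{\square_N\}$ with
$$\deg\square_N=2N-\dim\square,\qquad U\square_N=\square_{N-1}.$$
Let $C^-$ be the span of the $\square_N$ with $N<w(\square)$, and put $C^+=C^\infty/C^-$. Thus $C^+$ is a direct sum of towers, one for each cube, and
$$\bH^q:=H^q(C^+,\delta)=\bigoplus_NH^q_c(S_N;\F).$$
For the cubes with vertices in $\sigma$ and the weight (\ref{eq:w}), this is $\bH^q(\Lambda,\sigma)$.

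Fix a total order $\prec$ on the vertices such that $w(x)<w(y)$ implies $x\prec y$, and such that each vertex has only finitely many successors of the same weight. Let $\tp(\square)$ be the largest vertex of $\square$. Let $C(x)$ be the finite complex spanned by the cubes with $\tp(\square)=x$, with the differential induced by $\delta$. Its Euler characteristic is $i(x)$. We call $x$ \emph{critical} if $A(x):=H^*(C(x))$ is non--zero.

\begin{bekezd}\label{be:alg}{\bf Towers and perturbations.}
We use three standard facts.

(i) A non--zero homogeneous map between two towers is determined by its degree. It is surjective, and it lifts uniquely to an isomorphism between the corresponding copies of $\F[U,U^{-1}]$.

(ii) If a complex and its homology are both direct sums of towers, then the complex deformation retracts onto its homology over $\F[U]$. Indeed, the cycles and the boundaries are divisible, hence injective.

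(iii) Let $(\iota,p,\eta)$ be the inclusion, projection and homotopy of a deformation retraction of a complex with differential $D_0$ onto its homology. Let $D=D_0+\epsilon$ be another differential, with $\eta\epsilon$ locally nilpotent. The perturbation lemma says that the complex with differential $D$ is homotopy equivalent to the homology of $D_0$ equipped with the differential $p\epsilon(1+\eta\epsilon)^{-1}\iota$. The equivalences are $(1+\eta\epsilon)^{-1}\iota$ and $p(1+\epsilon\eta)^{-1}$.
\end{bekezd}

\begin{bekezd}\label{be:tw}{\bf Twisted differentials.}
An operator on $C$ is \emph{local of order $j$} if it maps each cube $\square$ to a sum of cubes which have $\square$ as a face of codimension $j$. It is \emph{raising} if all these cubes have top vertex $\succ\tp(\square)$. A \emph{twisted differential} is an operator
$$D=\delta+\sum_{j\geq1}U^{-j}h_{2j+1}$$
on $C^\infty$, with $h_{2j+1}$ local of order $2j+1$, such that $D^2=0$ and $D(C^-)\subset C^-$. The last condition means that $h_{2j+1}$ increases the weights by at least $j$. In particular $h_{2j+1}$ is raising.

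Twisted differentials are recognized as follows. Take an $\F[U]$--linear differential of degree $-1$ on $C^+$ which maps the tower of each cube to the towers of the cubes properly containing it. Suppose that all its components of codimension one are non--zero. By (\ref{be:alg})(i) it lifts to $C^\infty$, and by the degrees only odd codimensions occur. Hence it is a twisted differential.
\end{bekezd}

\begin{lemma}\label{lem:gauge}
For each twisted differential $D$ there is an automorphism
$$\Phi=1+\sum_{1\leq j\leq r/2}U^{-j}\varphi_{2j}$$
of $C^\infty$ with $D\Phi=\Phi\delta$, where $\varphi_{2j}$ is raising and local of order $2j$. Its inverse has the same form.
\end{lemma}

\begin{proof}
We first show that a raising local operator $h$ of order $a\geq3$ with $\delta h+h\delta=0$ can be written as $\delta\varphi+\varphi\delta$, with $\varphi$ raising and local of order $a-1$.

For a cube $\square$ of positive dimension, let $\frc(\square)$ be the union of its faces which do not contain $\tp(\square)$. This set is contractible, and $\frc(\square')\subset\frc(\square)$ for every face $\square'$ of $\square$. A local operator is raising exactly when its transpose sends each $\square$ to a chain in $\frc(\square)$. So we have $\partial h^t=h^t\partial$, and we look for $\varphi^t$, carried by $\frc$, with
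\begin{equation}\label{eq:carrier}
\partial\varphi^t(\square)=h^t(\square)+\varphi^t(\partial\square).
\end{equation}
For an $a$--cube $\square$, let $\alpha(\square)\in\F$ be the sum of the coefficients of the $0$--chain $h^t(\square)$. Then $\alpha$ is a cocycle on $\R^r$, hence the coboundary of a cochain $\beta$. On an $(a-1)$--cube let $\varphi^t(\square)$ be $\beta(\square)$ times any vertex of $\frc(\square)$, and on cubes of lower dimension let it be zero. For $\dim\square\geq a$ the right hand side of (\ref{eq:carrier}) is, inductively, a reduced cycle in $\frc(\square)$. So it is a boundary there, and this defines $\varphi^t(\square)$.

Now let $U^{-j}h$ be the first non--zero term of $D-\delta$. The equation $D^2=0$ gives $\delta h+h\delta=0$. Choose $\varphi$ as above and conjugate $D$ by $1+U^{-j}\varphi$. This removes $U^{-j}h$. The later terms remain local and raising, because the raising operators form an ideal among the local ones. The process stops, since local operators of order greater than $r$ vanish. The product of the conjugating operators is $\Phi$.
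\end{proof}

Since local operators do not decrease the weights, $U^{\lfloor r/2\rfloor}\Phi$ and $U^{\lfloor r/2\rfloor}\Phi^{-1}$ preserve $C^-$. This gives the following.

\begin{proposition}\label{prop:inter}
Let $D$ be a twisted differential and $m=\lfloor r/2\rfloor$. There are $\F[U]$--linear maps of degree $-2m$ in both directions between $\bH^*$ and $H(C^+,D)$, whose compositions equal $U^{2m}$.
\end{proposition}

\begin{bekezd}\label{be:fin}{\bf The critical vertices.}
Write a twisted differential as $D=D_0+\epsilon$, where $D_0$ is the sum of the differentials of the complexes $C(x)$. Then $\epsilon$ strictly increases the top vertex. Retract each $C(x)$ onto $A(x)$. All the cubes in $C(x)$ have weight $w(x)$, so this gives a retraction of $(C^+,D_0)$ onto
$$A^+=\bigoplus_xA(x)\otimes\et^+_{2w(x)},$$
where the degrees on $A^q(x)$ are shifted by $-q$.

The operator $\eta\epsilon$ is locally nilpotent. Indeed, it preserves the degree, and the cubes which occur in a given degree of $C^+$ have weights bounded from above. By the choice of $\prec$, an increasing sequence of vertices with bounded weights is finite. Each cube has finitely many images, so K\"onig's lemma applies. By (\ref{be:alg})(iii), the complex $(C^+,D)$ is homotopy equivalent to $A^+$ with some differential. If $D=\delta$, this differential preserves $N$ and raises $q$ by one.
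\end{bekezd}

\begin{proposition}\label{prop:sep}
Assume that there are finitely many critical vertices, and that any two of them have weights differing by at least $m=\lfloor r/2\rfloor$. Then $H(C^+,D)\cong\bH^*$ as graded $\F[U]$--modules, for every twisted differential $D$.
\end{proposition}

\begin{proof}
Compose $U^m\Phi$ with the equivalences of (\ref{be:fin}). We get a chain map between the two differentials on $A^+$. It equals $U^m$ plus terms which map $A(x)$ to $A(y)$ with $x\prec y$. Lift it to $A^\infty=\bigoplus A(x)\otimes\F[U,U^{-1}]$ and divide by $U^m$.

The result $\Psi$ is a unitriangular chain isomorphism of degree $0$. Its component from $A^q(x)$ to $A^{q'}(y)$ involves $U^{-j}$ with $2j=q'-q\leq r$. Since $w(y)-w(x)\geq m\geq j$, the map $\Psi$ preserves the kernel of $A^\infty\to A^+$. So does $\Psi^{-1}$, which is a polynomial in $\Psi$. Hence $\Psi$ induces an isomorphism on $A^+$.
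\end{proof}

\begin{lemma}\label{lem:crit}
For the weight (\ref{eq:w}), every critical vertex $k$ satisfies
$$|(k,E_v)|\leq2\sum_{u\in\cV}|(E_u,E_v)|\qquad\mbox{for all $v\in\cV$.}$$
In particular, there are only finitely many critical vertices.
\end{lemma}

\begin{proof}
Suppose that the inequality fails for $v$, and let $\varepsilon$ be the sign of $(k,E_v)$. For any $k'=k+2\sum_{u\neq v}\varepsilon_uE_u$ with $\varepsilon_u\in\{0,\pm1\}$ we have $\varepsilon(k',E_v)>|E_v^2|$. Hence
$$w(k'+2\varepsilon E_v)<w(k')<w(k'-2\varepsilon E_v).$$
Therefore the cubes with top vertex $k$ occur in pairs: a cube not involving the direction $v$, and its product with the segment $[0,2\varepsilon E_v]$. So $C(k)$ is the cone of an isomorphism. The finiteness follows from $\det\Lambda\neq0$.
\end{proof}

\section{The proofs of Theorems A, B and C}

\subsection{The $H$--function of an admissible network}

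\begin{proposition}\label{prop:sharp}
Let $\Gamma$ be a network whose weights are $\geq0$ and whose form (\ref{eq:form}) is positive definite. Then $M(\Gamma)$ is an $L$--space, and
$$d(M(\Gamma),\sigma)=\min_{k\in\sigma}\frac{k^2-n}{4}\qquad\mbox{for all $\sigma$.}$$
\end{proposition}

\begin{proof}
Let $Y=-M(\Gamma)$. For a $spin^c$--structure $k$ on the negative definite manifold $-X(\Gamma)$, let $\theta_k\in\HFh(Y)$ be the image of the generator of $\HFh(S^3)$ under the cobordism map. In terms of the positive form, $\theta_k$ has degree $(n-k^2)/4$. So only finitely many $\theta_k$ are non--zero. We prove by induction on $\sum c_e$ that
\begin{quote}
$Y$ is an $L$--space, and the elements $\theta_k$ span $\HFh(Y)$.
\end{quote}
This suffices. Indeed, $d(Y,[k])\geq(n-k^2)/4$ for all $k$ by \cite{OS1}, and equality holds when $Y$ is an $L$--space and $\theta_k\neq0$.

By Lemma \ref{lem:top}(c) we may erase the loops of $\widehat\Gamma$, as well as the edges of weight $0$. Positive definiteness then means that $\widehat\Gamma$ is connected. If $\widehat\Gamma$ is a tree $T$ with all weights $1$, then $\cK(\Gamma,T)$ is an unlink with framings $+1$, and the claim is clear.

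Otherwise there is an edge $e$ whose weight can be lowered by one without losing definiteness. Let $\Gamma'$ be the network obtained in this way. Choose a spanning tree $T$ containing $e$, say $e=e_v$. By Lemma \ref{lem:top}(b), the manifolds $Y_0=-M(\Gamma/e)$, $Y$ and $Y'=-M(\Gamma')$ form a surgery triad, and
$$|H_1(Y)|=|H_1(Y_0)|+|H_1(Y')|.$$
The claim holds for $Y_0$ and $Y'$ by induction. Since $\dim\HFh(Y)\geq|H_1(Y)|$, the exact triangle reduces to
$$0\to\HFh(Y_0)\stackrel{f}{\to}\HFh(Y)\stackrel{g}{\to}\HFh(Y')\to0,$$
and $Y$ is an $L$--space.

The cobordism defining $f$ is the handle which turns $-X(\Gamma/e)$ into $-X(\Gamma)$. By the composition law \cite{OS3}, the image of $f$ lies in the span of the $\theta_k$.

The cobordism defining $g$ is a $(-1)$--framed handle along a meridian of the $v$--th component. Its union with $-X(\Gamma)$ is the blow--up of $-X(\Gamma')$. Let $\rho$ be the functional with $\rho(E_u)=\delta_{uv}$. The composition law and the blow--up formula \cite{OS3} give
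$$g(\theta_k)=\theta'_{k-\rho}+\theta'_{k+\rho}.$$
Every characteristic element for $\Gamma'$ has the form $k-\rho$, and $\theta'_{k-\rho}$ is the finite sum $\sum_{j\geq0}g(\theta_{k+2j\rho})$. Thus $g$ maps the span of the $\theta_k$ onto $\HFh(Y')$. This span contains the kernel of $g$, so it is all of $\HFh(Y)$.
\end{proof}

\begin{theorem}\label{th:type}
If $(\Gamma,T)$ is an admissible network, then $\cK(\Gamma,T)$ is of lattice type, and its components are unknotted.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:top}(b), every sublink is again the link of an admissible network. A single component is the link of a network with one free vertex, hence an unknot by Lemma \ref{lem:top}(c). It also follows that it is enough to prove (\ref{eq:H}) for $I=\cV$.

Large framings on $\cK(\Gamma,T)$ correspond to large weights on $T$. Then all the weights are $\geq0$ and the form is positive definite. By Proposition \ref{prop:sharp}, $\cK(\Gamma,T)$ is an $L$--space link.

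Fix $s$, and take the framing matrix $\Lambda+t\cdot\mathrm{Id}$ with $t\gg0$. Choose $k$ with $s(k,\cV)=s$. For $l\in L$ write $2l-E_\cV=\sum y_vE_v$, so that all the $y_v$ are odd. Then
$$(k+2l)^2=(k+E_\cV)^2+4\sum s_vy_v+y^{T}\Lambda y+t\sum y_v^2 .$$
For $t$ large, the minimum is attained at a point with all $y_v=\pm1$, that is, at $l=E_J$ for some $J$. Comparing Proposition \ref{prop:sharp} with Theorem \ref{th:MO}(b), we get
$$H_\cV(s)=\max_J\frac{k^2-(k+2E_J)^2}{8}=\max_J\big(w(k+2E_J)-w(k)\big).$$
By (\ref{eq:diff}) this is (\ref{eq:H}).
\end{proof}

\begin{bekezd}{\bf The proof of Theorem A.}
By Theorem \ref{th:P}, write the manifold as $M(\Gamma)$. Erase the loops and split the other edges into parallel ones, so that each edge between free vertices has weight $\pm1$. We call the present free vertices \emph{old}.

Let $e$ be an edge of weight $-1$ between old vertices $u$ and $v$. Instead of twisting along $e$, keep $C_e$ as a surgery curve with framing $+1$. Tilt $C_e$ about the axis $e$ until it lies almost in the plane. One half of it then passes over both $K_{\{u\}}$ and $K_{\{v\}}$, and the other half passes under both. So $C_e$ becomes a planar circle clasped once with each of them, and the two clasps have opposite signs.

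In other words, $e$ is replaced by a new free vertex $z_e$, joined to $u$ by an edge of weight $+1$ and to $v$ by an edge of weight $-1$, after interchanging $u$ and $v$ if necessary. The correct framings are restored by grounded edges of weights $+1$, $-1$ and $+1$ at $z_e$, $u$ and $v$ respectively. Do this for every such $e$. Finally, replace the grounded edges at each old vertex by a single one, whose weight is their sum (possibly $0$). None of these steps changes the 3--manifold.

Let $T$ consist of the grounded edges at the old vertices and of the edges $z_ev$ of weight $-1$. Each old vertex is joined in $T$ to the root, and each $z_e$ is a leaf attached to an old vertex. So $T$ is a spanning tree of $\widehat\Gamma$. All the other edges have weight $+1$, hence the network is admissible. Lemma \ref{lem:top}(a) and Theorem \ref{th:type} finish the proof. \qed
\end{bekezd}

\subsection{The identification of the Euler characteristic with the Seiberg--Witten invariant}

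From now on $\cK$ is of lattice type and $\det\Lambda\neq0$. We fix $\sigma$, and $C^+$ is the complex of (\ref{ss:lat}) for the weight (\ref{eq:w}).

\begin{proposition}\label{prop:tw}
There is a twisted differential $D$ such that $H(C^+,D)\cong HF^+(-M,\sigma)$ as graded $\F[U]$--modules.
\end{proposition}

\begin{proof}
By (\ref{eq:H}) and (\ref{eq:diff}),
$$w(k)+H_I(s(k,I))=w((k,I)).$$
Take the graded dual of each factor in Theorem \ref{th:MO}(a). We obtain a complex $\bigoplus_\square\frA(\square)^\vee$ whose homology is $HF^+(-M,\sigma)$. Each summand is a direct sum of towers. Its homology is a single tower, with lowest degree $2w(\square)-\dim\square$; this is the tower of $\square$ in $C^+$.

Retract each summand onto its homology by (\ref{be:alg})(ii), and apply (\ref{be:alg})(iii). The perturbation increases the dimension of the cubes, so the nilpotence condition holds. The resulting differential on $C^+$ maps the tower of $\square$ to the towers of the cubes properly containing $\square$. Its components of codimension one are the maps induced on the homology of the summands, and these are non--zero by Theorem \ref{th:MO}(a). By (\ref{be:tw}) it is a twisted differential.
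\end{proof}

Filtering $(C^+,D)$ by the dimension of the cubes gives the spectral sequence of Theorem C(a). The filtration is finite. A differential which raises the dimension by $j$ has degree $-1$, so $j$ is odd.

\begin{bekezd}{\bf The proof of Theorem B.}
By (\ref{be:fin}) and Lemma \ref{lem:crit}, $\bH^*$ is the homology of a complex consisting of finitely many towers. Hence each $\bH^q$ is a finite sum of towers and a finite module. By Propositions \ref{prop:inter} and \ref{prop:tw}, the total number of towers is the same as in $HF^+(-M,\sigma)$, namely one.

To locate this tower, write $L\otimes\R=P\oplus P^\perp$, where $P$ is positive definite of dimension $b^+$. If $x\in\square$, then $|w(\square)+x^2/8|\leq c\,(1+|x|)$ for a constant $c$. Consequently $P\subset S_N$ for all large $N$, and the projection $S_N\to P$ is proper. So $H_c^{b^+}(S_N)\neq0$ for all large $N$, and the tower lies in $\bH^{b^+}$.

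For a module $Q$ consisting of one tower and a finite part, and for large $a\in d(Q)+2\Z$, one has
$$eu(Q)=\sum_{j\leq a}(-1)^{a-j}\dim Q_j-\frac a2-1 .$$
In large degrees $\bH^*$ is concentrated in one parity. Hence no differential of the spectral sequence starts in degree $a+1$, and the right hand side is the same on every page. Thus $eu(\bH^*)=eu(HF^+(-M,\sigma))$. Together with (\ref{eq:RN}) this proves the first equality.

For the second one, (\ref{be:fin}) gives
$$\sum_q(-1)^q\dim H^q_c(S_N)=\sum_{w(k)\leq N}i(k).$$
Suppose that the tower starts at the level $N_0$, so that $d(\bH^*)=2N_0-b^+$. Let $\chi$ be the Euler characteristic of the finite part, with the parity of the tower counted positively. Summing over all $N\leq N_1$, with $N_1$ large, we obtain
$$(-1)^{b^+}(N_1-N_0+1+\chi)=\sum_ki(k)\,(N_1-w(k)+1).$$
Therefore $\sum_k i(k)=(-1)^{b^+}$, and
$$eu(\bH^*)=\frac{b^+}{2}-N_0+\chi=(-1)^{b^+}\sum_ki(k)\Big(\frac{b^+}{2}-w(k)\Big).$$
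By (\ref{eq:w}) this is the stated formula. \qed
\end{bekezd}

\begin{example}
Join two free vertices by an edge of weight $2$, and add grounded edges of weights $-3$ and $-5$. The link is the torus link $T(2,4)$ with framings $-1$ and $-3$. Blowing down the first component shows that $M$ is the $(+1)$--surgery on the right--handed trefoil.

Here $b^+=1$ and $\sign\Lambda=0$. In suitable coordinates $(x,y)$ on the vertices, with $u=x+2y$, the weight is
$$w=\tfrac12+\tfrac12u(u-1)-\tfrac12y(y-1).$$
The set $S_N$ is properly homotopy equivalent to two rays for $N\leq1/2$, and to a line for $N\geq3/2$. So $\bH^*=\bH^1=\et_2^+$ and $\frsw(M)=1$. These are the Floer homology of the Poincar\'e sphere $-M$ and the Casson invariant of $M$.
\end{example}

\subsection{The reduction to the bad edges}\label{ss:red}

Let $\cK=\cK(\Gamma,T)$ come from an admissible network with $b$ bad edges. Fix $k\in\sigma$, and identify $k+2l$ with $l\in L$. In the coordinates $x_e$, $e\in T$, write
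$$L\otimes\R=\R^b\times\R^{n-b},$$
where the first factor corresponds to the bad edges. Each cube is a product $\beta\times\gamma$.

\begin{lemma}\label{lem:fibre}
For a cube $\beta\subset\R^b$, the number $\bar w(\beta)=\max_\gamma w(\beta\times\gamma)$ is finite. Let $S_N(\beta)\subset\R^{n-b}$ be the union of the cubes $\gamma$ with $w(\beta\times\gamma)\leq N$. Then $H_c^*(S_N(\beta))=0$ for $N<\bar w(\beta)$, and $S_N(\beta)=\R^{n-b}$ for $N\geq\bar w(\beta)$.
\end{lemma}

\begin{proof}
Let $\phi$ be the convex piecewise linear function which interpolates $x\mapsto x^2/2$ at the integers. By (\ref{eq:form}), the function
$$W(l)=w(k)-\tfrac12(k,l)-\sum_ec_e\,\phi(x_e(l))$$
on $L\otimes\R$ extends the weight of the vertices.

It is affine on each cell of the arrangement of the hyperplanes $x_e=j$, $j\in\Z$, and every cube is a union of such cells. At a vertex of the arrangement, the edges with $x_e\in\Z$ connect all the vertices of $\widehat\Gamma$ to the root, so that point lies in $L$. Hence $w(\square)=\max_\square W$ for every cube.

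On $\beta\times\R^{n-b}$ the terms of the bad edges are affine, and all the other edges have $c_e\geq0$. So $W$ is concave there, and so is $W_\beta(y)=\max_{z\in\beta}W(z,y)$. The remaining edges of $T$ have $c_e>0$, hence $W_\beta(y)\to-\infty$ as $y\to\infty$. Thus $\bar w(\beta)=\max W_\beta$ is finite, and the last statement follows.

Let $N<\bar w(\beta)$. The set $G=\{W_\beta>N\}$ is open, convex and non--empty. The complement $O$ of $S_N(\beta)$ is the union of the open cubes which meet $G$. Subdivide barycentrically, choosing the centre of each of these cubes inside $G$. Then $O$ deformation retracts onto the full subcomplex spanned by these centres, which lies in $G$ by convexity. As $G\subset O$, the open set $O$ is contractible. By Poincar\'e duality, $H^*_c(O)\to H^*_c(\R^{n-b})$ is an isomorphism. Hence $H^*_c(S_N(\beta))=0$.
\end{proof}

Note that $\bar w(\beta)$ is the maximum of $\bar w$ on the vertices of $\beta$. So $(\R^b,\bar w)$ is a weighted lattice as in (\ref{ss:lat}). Let $(\bar C^+,\bar\delta)$ be its complex, with all the degrees lowered by $n-b$.

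\begin{proposition}\label{prop:red}
One has $(C^+,\delta)\simeq(\bar C^+,\bar\delta)$. For every twisted differential $D$ on $C^+$ there is a twisted differential $\bar D$ on $\bar C^+$ with $(C^+,D)\simeq(\bar C^+,\bar D)$.
\end{proposition}

\begin{proof}
Let $C^+(\beta)$ be the sum of the towers of the cubes $\beta\times\gamma$, and let $D_\beta$ be the component of $D$ which preserves it. Filter $C^+(\beta)$ by $\dim\gamma$. By Lemma \ref{lem:fibre}, the homology of $\delta_\beta$ is a single tower, lying in $\dim\gamma=n-b$ and starting at the level $\bar w(\beta)$. So the spectral sequence of this filtration degenerates, and $D_\beta$ has the same homology. This is the tower of $\beta$ in $\bar C^+$.

Apply (\ref{be:alg})(ii) and (iii). We get a differential $\bar D$ on $\bar C^+$ which maps the tower of $\beta$ to the towers of the cubes properly containing $\beta$. Its component for a pair $\beta\subset\beta'$ of codimension one is induced by the corresponding component of $D$. Both homologies are concentrated in $\dim\gamma=n-b$, so only $\delta$ contributes to this map. At large levels it is the identity of $H_c^{n-b}(\R^{n-b})$. Hence $\bar D$ is a twisted differential by (\ref{be:tw}).

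If $D=\delta$, the retractions can be chosen to preserve the level $N$. Then $\bar D$ preserves $N$ too, and therefore $\bar D=\bar\delta$.
\end{proof}

\begin{bekezd}{\bf The proof of Theorem C.}
Part (a) was proved after Proposition \ref{prop:tw}. By Propositions \ref{prop:tw} and \ref{prop:red}, the modules $\bH^*(\Lambda,\sigma)$ and $HF^+(-M,\sigma)$ are the homologies of the standard and of a twisted differential on a weighted lattice of rank $b$. (If no network is given, then $b=n$ and no reduction is needed.)

Proposition \ref{prop:inter} provides the maps of (b). They preserve the towers and are non--zero on them. A non--zero map $\et_d^+\to\et_{d'}^+$ of degree $-2m$ exists only if $d'\geq d-2m$, so $|d-d'|\leq2m$. The maps also descend to the quotients by the towers. Hence, if $U^a$ annihilates one reduced part, then $U^{a+2m}$ annihilates the other. This proves (b).

If $b\leq2$, there are no faces of codimension $\geq3$, so every twisted differential is the standard one. This proves (c).

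For (d), multiplying the weights by $t$ keeps the network admissible and replaces $\Lambda$ by $t\Lambda$. Identify $L\otimes\R$ with $\R^n$, and represent each $spin^c$--structure by $k=-2\xi$ with $\xi\in[0,1)^n$. These points $\xi$ form the intersection of the unit cube with a translate of the lattice $(t\Lambda)^{-1}\Z^n$. So they become equidistributed as $t\to\infty$. Up to a constant,
$$w(k+2l)=-\tfrac t2\,(l-\xi)^T\Lambda\,(l-\xi).$$
By Lemma \ref{lem:crit}, if $k+2l$ is critical, then $l$ belongs to a finite set independent of $t$ and $\xi$. For two distinct elements $l,l'$ of this set, the difference $w(k+2l)-w(k+2l')$ is $t$ times a fixed non--constant affine function of $\xi$. Thus the hypothesis of Proposition \ref{prop:sep} holds unless $\xi$ lies within a distance $O(1/t)$ of a fixed finite union of hyperplanes. The proportion of such $\xi$ tends to $0$. For all the others, Propositions \ref{prop:sep} and \ref{prop:tw} give the isomorphism. \qed
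\end{bekezd}

\end{document}
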